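\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}

\title{A Subcritical Local Limit Theorem for the Derrida--Retaux Model\\
and a Proof of the Dual Derrida--Retaux Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\keywordsandmsc}{%
  \begingroup
  \renewcommand{\thefootnote}{}%
  \footnotetext{%
    \noindent\textbf{Keywords.}
    Derrida--Retaux model; subcritical regime; local limit theorem;
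    Yaglom limit; log-periodic oscillations.

    \noindent\textbf{2020 Mathematics Subject Classification.}
    60J80, 82B44.%
  }%
  \endgroup}

\begin{document}
\maketitle
\keywordsandmsc

\begin{abstract}
Consider the Derrida--Retaux recursion
$X_{n+1}=(X_{n,1}+\cdots+X_{n,m}-1)^+$, where $X_0$ equals a positive
integer-valued variable $X^*$ with probability $p$ and is zero otherwise. For
every $p$ below the critical value $p_c$, we prove that
\[
\gamma(p):=-\lim_{n\to\infty}\frac1n\log\Pp(X_n>0)
=-\lim_{n\to\infty}\frac1n\log\E[X_n]
\]
exists and equals $\log(s_p/m)$, where $s_p$ is given explicitly by the law of
$X_0$. If $\E[x^{X^*}]<\infty$ for some $x>m$, a condition that is also
necessary, it follows that
\[
\gamma(p)\sim\frac1{p_c}
\left(\frac{6\,(p_c-p)}{\E[X^*(X^*+1)((m-1)X^*-1)m^{X^*}]}\right)^{1/2},
\qquad p\uparrow p_c.
\]
This is the sharp form of the dual Derrida--Retaux conjecture, for which Chen,
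Hu and Shi had obtained bounds of the form $(p_c-p)^{1/2+o(1)}$.

We then determine the subexponential factor. When $s_p$ lies inside the disc of
convergence of the generating function, we bound the tilted probability mass
function (p.m.f.) of $X_n$ and its increments, and deduce a uniform local limit
theorem by interpolation. It yields
\[
\Pp(X_n>0)\sim\frac{\Psi(n)}{s_p-1}\,n^{\nu-1}\left(\frac m{s_p}\right)^n,
\]
with an explicit exponent $\nu>1$ and a positive log-periodic function $\Psi$
that is never constant. Conditionally on $X_n>0$, the law of $X_n$ converges to
a geometric law with ratio $1/s_p$.
\end{abstract}

\section{Introduction}

The recursion
\begin{equation}\label{eq:model}
X_{n+1}\stackrel{d}{=}(X_{n,1}+\cdots+X_{n,m}-1)^+,
\end{equation}
where $m\geq2$ and the $X_{n,i}$ are independent copies of $X_n$, was studied by
Collet, Eckmann, Glaser and Martin \cite{cegm} in connection with spin glasses.
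Derrida and Retaux \cite{dr} proposed it as a model of depinning under strong
disorder. Let $X_0$ have law $(1-p)\delta_0+pP_{X^*}$, where $X^*$ takes values
in $\{1,2,\ldots\}$ and $\Pp(X^*\geq2)>0$. The free energy
$\lim_nm^{-n}\E[X_n]$ is positive exactly when $p$ exceeds
\begin{equation}\label{eq:pc}
p_c=\frac1{1+\E[((m-1)X^*-1)m^{X^*}]};
\end{equation}
see \cite{cegm} and \cite[Theorem 1]{cdhls}.

Derrida and Retaux predicted that the free energy behaves as
$\exp(-(K+o(1))(p-p_c)^{-1/2})$ when $p\downarrow p_c$. Chen, Dagard, Derrida,
Hu, Lifshits and Shi \cite[Theorem 1.1]{cddhls} confirmed the exponent $1/2$. At
$p=p_c$, Chen, Hu and Shi \cite{chs-critical} proved that
$\Pp(X_n>0)=n^{-2+o(1)}$. Both results hold under moment assumptions, and
further predictions are collected in \cite{cdhls,ds}.

This paper concerns the remaining regime, $p<p_c$. Chen, Hu and Shi
\cite{chs-dual} proposed a dual version of the conjecture, in which the exponent
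$1/2$ governs the rate at which $X_n$ dies out. In its sharp form, it asserts
that the limits
\begin{equation}\label{eq:gamma}
\gamma(p):=-\lim_{n\to\infty}\frac1n\log\Pp(X_n>0)
=-\lim_{n\to\infty}\frac1n\log\E[X_n]
\end{equation}
exist and are asymptotic to a constant multiple of $(p_c-p)^{1/2}$. Under an
exponential moment assumption, they showed that the upper and lower rates are
both of the form $(p_c-p)^{1/2+o(1)}$. Exact computations are possible in
variants of the model that preserve a two-parameter family of laws; see
\cite{hmp,ahm} and the references there. For \eqref{eq:model} itself, we know of
no earlier formula for the rate at any $p\in(0,p_c)$ where it is positive.

Our first result gives the rate throughout the subcritical regime, with no
additional assumption. Put $\sigma(t)=1+t+\cdots+t^{m-1}$ and
\begin{equation}\label{eq:H}
H(t)=\E\Bigg[\sigma(t)^{X^*}\sum_{j=1}^{(m-1)X^*-1}t^{-j}\Bigg],\qquad
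t_p=\sup\left\{t\geq1:H(t)\leq\frac1p-1\right\},\qquad s_p=\sigma(t_p).
\end{equation}
Theorem \ref{thm:rate} states that $\gamma(p)=\log(s_p/m)$. Expanding $H$ at
$t=1$ then proves the dual conjecture and identifies its constant (Theorem
\ref{thm:dual}). In the basic example $m=2$, $X^*=2$, where $p_c=1/5$, the
formula becomes
\[
\lim_{n\to\infty}\Pp(X_n>0)^{1/n}=1-\sqrt{\frac{1-5p}{1-p}},\qquad 0<p<\frac15.
\]

The rate leaves open the size of $\Pp(X_n>0)$ and the conditional law of $X_n$.
Suppose that $\E[x^{X^*}]<\infty$ for some $x>s_p$, as is always the case for
bounded $X^*$. We prove a uniform local limit theorem for the tilted probability
mass function (p.m.f.) $s_p^k\,\Pp(X_n=k)$ (Theorem \ref{thm:llt}). From it we
obtain an asymptotic equivalent of $\Pp(X_n>0)$ and a geometric Yaglom limit
(Theorem \ref{thm:sharp}). The equivalent contains a power of $n$ whose exponent
varies with $p$, and a factor that oscillates periodically in $\log n$. Heavier
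tails lead to a different behaviour, described in Proposition \ref{prop:heavy}.

Subtracting the recurrences for the generating function at two suitably
paired points removes the unknown quantity $\Pp(X_n=0)$ and locates $s_p$;
when the two points merge, one recovers an identity of \cite{cegm}. The last
part of the proof of Theorem \ref{thm:llt} follows the work of Trinas and Valle \cite{tv} on the
elephant random walk. They subtract an exact recurrence from a shifted copy of
itself, observe that the differences satisfy a closed recurrence, and use the
resulting bounds to pass from weak to local convergence by interpolation. Applied to
the tilted p.m.f., such a subtraction gives the regularity required by the interpolation
argument of \cite{tv}. Our recurrence is nonlinear, so the contraction has to be
measured in a Fourier norm. That step follows the classical treatment of
Galton--Watson processes \cite{dubuc-seneta}. Log-periodic corrections are
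familiar for those processes \cite{harris,dubuc} and for the iteration of a
fixed polynomial \cite{odlyzko}.

\section{The model and the difference recurrence}

Throughout the paper, $\E[X^*m^{X^*}]<\infty$, which means that $p_c>0$, and
$0<p<p_c$. The letter $C$ denotes finite constants that may depend on $m$, on
the law of $X_0$ and on auxiliary parameters that have been fixed. Write
\[
G_n(x):=\E[x^{X_n}],\qquad \pi_n:=\Pp(X_n>0).
\]
By \eqref{eq:model},
\begin{equation}\label{eq:gf}
xG_{n+1}(x)=G_n(x)^m+(x-1)G_n(0)^m.
\end{equation}
In particular, all the $G_n$ are finite at the same points $x>0$. Their common
radius of convergence $R\in[m,\infty]$ does not depend on $p$.

We first recall an identity from \cite{cegm,cdhls}. Let
$b_n=G_n(m)-m(m-1)G_n'(m)$. Differentiating \eqref{eq:gf} at $x=m$ and
eliminating $G_n(0)$ gives $b_{n+1}=G_n(m)^{m-1}b_n$. Since
$b_n=\E[(1-(m-1)X_n)m^{X_n}]\leq1$ and $b_0=1-p/p_c$,
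\begin{equation}\label{eq:product}
\prod_{i=0}^{n-1}G_i(m)^{m-1}=\frac{b_n}{b_0}\leq\frac{p_c}{p_c-p}.
\end{equation}
Hence $\sum_n(G_n(m)-1)<\infty$.

Now let $t>1$ satisfy $G_0(\sigma(t))<\infty$. Note that
$1<\sigma(1/t)<m<\sigma(t)$, and define
\[
A_n(t):=G_n(\sigma(t)),\qquad B_n(t):=t\,G_n(\sigma(1/t)),\qquad
D_n(t):=A_n(t)-B_n(t).
\]
Evaluate \eqref{eq:gf} at $x=\sigma(1/t)$ and multiply by $t^m$. Because
\[
t^m\sigma(1/t)=t\,\sigma(t),\qquad t^m(\sigma(1/t)-1)=\sigma(t)-1,
\]
the sequences $(A_n)$ and $(B_n)$ both solve
\[
\sigma(t)\,y_{n+1}=y_n^m+(\sigma(t)-1)G_n(0)^m.
\]
The last term cancels on subtraction, and we are left with
\begin{equation}\label{eq:two-point}
D_{n+1}=\frac{D_n}{\sigma(t)}\sum_{j=0}^{m-1}A_n^jB_n^{m-1-j}.
\end{equation}
Thus the sign of $D_n$ does not depend on $n$. The initial value is
\begin{equation}\label{eq:D0}
D_0(t)=\E\left[\sigma(t)^{X_0}\left(1-t^{1-(m-1)X_0}\right)\right]
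=p\,(t-1)\left(H(t)-\frac1p+1\right),
\end{equation}
with $H$ as in \eqref{eq:H}.

To study $H$, fix $k$ with $(m-1)k\geq2$. Let $\xi_k$ be the sum of $k$ uniform
variables on $\{0,\ldots,m-1\}$ minus a uniform variable on
$\{1,\ldots,(m-1)k-1\}$, all independent. Then $\xi_k$ is symmetric about $0$,
and
\begin{equation}\label{eq:variance}
\E[\xi_k^2]=\frac{k(m^2-1)+((m-1)k-1)^2-1}{12}=\frac{(m-1)^2k(k+1)}{12}.
\end{equation}
In terms of these variables,
\begin{equation}\label{eq:cosh}
H(e^y)=\sum_{k:\,(m-1)k\geq2}\Pp(X^*=k)\,((m-1)k-1)\,m^k\,\E[\cosh(y\xi_k)].
\end{equation}
So $H$ is nondecreasing on $[1,\infty)$ and tends to infinity, and it is
continuous and strictly increasing where it is finite. For $t>1$, it is finite
if and only if $G_0(\sigma(t))<\infty$. Moreover, $H(1)=1/p_c-1<1/p-1$. It
follows that $1\leq t_p<\infty$. Monotone convergence gives $H(t_p)\leq1/p-1$,
so that $G_0(s_p)<\infty$ and $m\leq s_p\leq R$.

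\begin{proposition}\label{prop:trichotomy}
Let $t>1$.
\begin{enumerate}
\item[(i)] If $H(t)<1/p-1$, then $G_n(\sigma(t))-1\leq C(m/\sigma(t))^n$ for all $n$.
\item[(ii)] If $H(t)=1/p-1$, then $G_n(\sigma(t))=t\,G_n(\sigma(1/t))$ for all $n$.
\item[(iii)] If $H(t)>1/p-1$, then $\sup_nG_n(\sigma(t))=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $H(t)=\infty$, then (iii) is trivial, so we assume that $H(t)<\infty$. Part
(ii) follows from \eqref{eq:two-point} and \eqref{eq:D0}. Since $A_n\geq1$ and
$B_n\geq t$, the sum in \eqref{eq:two-point} is at least
$\sigma(t)-1+A_n^{m-1}$. Therefore
\begin{equation}\label{eq:growth}
|D_{n+1}|\geq|D_n|\left(1+\frac{A_n-1}{\sigma(t)}\right).
\end{equation}

In case (iii), $D_n>0$ and so $A_n>t$ for all $n$. By \eqref{eq:growth}, $D_n$
tends to infinity, and so does $A_n$.

In case (i), $D_n<0$, and hence $0<|D_n|\leq B_n\leq tG_n(m)\leq C$ by
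\eqref{eq:product}. Now \eqref{eq:growth} forces $\sum_n(A_n-1)<\infty$, that
is, $\prod_nA_n<\infty$. From \eqref{eq:gf} and $G_n(0)\leq1$,
\[
A_{n+1}-1\leq\frac{A_n^m-1}{\sigma(t)}\leq\frac m{\sigma(t)}A_n^{m-1}(A_n-1).
\]
Iterating this inequality proves (i).
\end{proof}

\section{The decay rate and the dual conjecture}

Proposition \ref{prop:trichotomy} identifies $s_p$ as the point beyond which the
generating functions cease to be bounded in $n$. We show here that this point
determines the decay of $X_n$.

\begin{theorem}[Exact decay rate]\label{thm:rate}
For every $p\in(0,p_c)$,
\[
\lim_{n\to\infty}\Pp(X_n>0)^{1/n}=\lim_{n\to\infty}\E[X_n]^{1/n}=\frac m{s_p}.
\]
\end{theorem}

\begin{proof}
For every $r>m/s_p$,
\begin{equation}\label{eq:upper}
\pi_n\leq\E[X_n]\leq G_n(m)-1\leq Cr^n.
\end{equation}
This follows from \eqref{eq:product} if $t_p=1$. Otherwise it follows from
Proposition \ref{prop:trichotomy}(i), with $t<t_p$ close to $t_p$.

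It remains to bound $\pi_n$ from below. Fix $t>t_p$ and $\lambda>\sigma(t)$.
There are pairs $(i,k)$, with $k$ arbitrarily large, such that
\[
\Pp(X_i=k)\geq\lambda^{-k}.
\]
Indeed, if there were not, $G_i(\sigma(t))$ would be bounded in $i$, contrary to
Proposition \ref{prop:trichotomy}(iii). Fix such a pair with $k>m$. For large
$n$, put $\ell=\lceil n/(k-m)\rceil$ and choose $j\geq1$ with
$m^{j-1}<\ell\leq m^j$.

Dropping the positive parts in \eqref{eq:model}, we see that $X_{i+j}$
stochastically dominates the sum of $m^j$ independent copies of $X_i$ minus
$1+m+\cdots+m^{j-1}$. The subtracted amount is at most $m\ell$. Requiring the
first $\ell$ copies to equal $k$ gives
\[
\Pp(X_{i+j}\geq n)\geq\lambda^{-k\ell}.
\]
Next, $X_n$ can be realized as a function of $m^{n-i-j}$ independent copies of
$X_{i+j}$, and it is positive as soon as one of them is at least $n$. Hence
\[
\pi_n\geq1-(1-\lambda^{-k\ell})^{m^{n-i-j}}
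\geq\frac12\min\{1,\,m^{n-i-j}\lambda^{-k\ell}\}.
\]
Since $j=O(\log n)$, we obtain $\liminf_n\pi_n^{1/n}\geq m\lambda^{-k/(k-m)}$.
Letting $k\to\infty$, then $\lambda\downarrow\sigma(t)$, and finally
$t\downarrow t_p$ completes the proof.
\end{proof}

\begin{theorem}[The dual Derrida--Retaux conjecture]\label{thm:dual}
Suppose that $\E[x^{X^*}]<\infty$ for some $x>m$, and put
$\Lambda=\E[X^*(X^*+1)((m-1)X^*-1)m^{X^*}]$. Then the rate in \eqref{eq:gamma}
satisfies
\[
\gamma(p)=\frac1{p_c}\sqrt{\frac6\Lambda}\;(p_c-p)^{1/2}+O(p_c-p),
\qquad p\uparrow p_c.
\]
If there is no such $x$, then $\gamma(p)=0$ for every $p\in(0,p_c)$.
\end{theorem}

\begin{proof}
If $R=m$, then $s_p=m$ and $\gamma(p)=0$. If $R>m$, then \eqref{eq:cosh} is
finite near $y=0$, and \eqref{eq:variance} gives
\[
H(e^y)=\frac1{p_c}-1+\frac{(m-1)^2\Lambda}{24}\,y^2+O(y^4).
\]
For $p$ close to $p_c$, the number $y=\log t_p$ is the positive solution of
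$H(e^y)=1/p-1$. Thus
\[
\left(\frac{m-1}2\,y\right)^2=\frac{6\,(p_c-p)}{\Lambda p_c^2}\,(1+O(p_c-p)).
\]
By Theorem \ref{thm:rate},
$\gamma(p)=\log(\sigma(e^y)/m)=\frac{m-1}2y+O(y^2)$, and the claim follows.
\end{proof}

\section{The uniform subcritical local limit theorem}

From here until the end of Section \ref{sec:survival}, we assume that
\begin{equation}\label{eq:interior}
s_p<R.
\end{equation}
This holds for all $p\in(0,p_c)$ if $R=\infty$ or $G_0(R)=\infty$, and for all
$p$ close to $p_c$ if $R>m$. Under \eqref{eq:interior}, $H$ is finite and
continuous near $t_p$. Consequently, $H(t_p)=1/p-1$ and $t_p>1$. We write
\begin{equation}\label{eq:parameters}
t=t_p,\qquad s=s_p,\qquad a=t-1,\qquad \rho=\frac ms,\qquad
\mu=\frac{mt^{m-1}}s,\qquad \nu=\frac{\log(1/\rho)}{\log\mu}.
\end{equation}
Since $m<s<mt^{m-1}$, we have $\rho<1<\mu$. The arithmetic--geometric mean
inequality gives $s>mt^{(m-1)/2}$. Hence $\rho\mu<1$, which means that $\nu>1$.

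Consider the polynomial
\[
\Phi(w):=\frac{(1+w)^m-1}s=w\,(\rho+Q(w)),
\]
where $Q$ has nonnegative coefficients and $Q(0)=0$. It fixes $0$ and $a$, with
$\Phi'(0)=\rho$ and $\Phi'(a)=\mu$. Let $(Z_n)$ be the Galton--Watson process
with $Z_0=1$ and offspring generating function $w\mapsto\Phi(aw)/a$, and let
$W=\lim_nZ_n/\mu^n$.

\begin{theorem}[Uniform subcritical local limit theorem]\label{thm:llt}
Assume \eqref{eq:interior}. The limit $L=\lim_n\mu^{-n}\E[X_ns^{X_n}]$ exists in
$(0,\infty)$. The measure $a\,\Pp(LW/a\in\cdot\,)$ has a bounded, uniformly
continuous density $f$ on $\R$, and
\begin{equation}\label{eq:llt}
\lim_{n\to\infty}\sup_{k\geq1}
\left|\mu^ns^k\,\Pp(X_n=k)-f\!\left(\frac k{\mu^n}\right)\right|=0.
\end{equation}
\end{theorem}

We begin with the recurrence for the tilted p.m.f. Put
$v_n(k)=s^k\Pp(X_n=k)$ for $k\geq1$ and $v_n(k)=0$ for $k\leq0$. Sorting by the
number of positive summands in \eqref{eq:model} gives
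\begin{equation}\label{eq:massrec}
v_{n+1}(k)=\rho(1-\pi_n)^{m-1}v_n(k+1)+U_n(k+1),\qquad k\geq1,
\end{equation}
where
\[
U_n:=\frac1s\sum_{j=2}^m\binom mj(1-\pi_n)^{m-j}v_n^{*j}.
\]
By Proposition \ref{prop:trichotomy}(ii), $t\leq G_n(s)\leq tG_n(m)$. Together
with \eqref{eq:upper}, this shows that for every $r\in(\rho,1)$,
\begin{equation}\label{eq:mass}
\pi_n=O(r^n),\qquad G_n(s)=t+O(r^n),\qquad \|v_n\|_1=a+O(r^n).
\end{equation}
Let polynomials act on sequences through convolution powers. Then
\begin{equation}\label{eq:approxrec}
v_{n+1}(k)=\Phi(v_n)(k+1)+e_n(k),\qquad k\in\Z,
\end{equation}
where $e_n\leq0$, $e_n(k)=0$ for $k<0$, and $\|e_n\|_1\leq C\pi_n$. Here we used
that $e_n(0)=-\rho v_n(1)$ and $v_n(1)\leq s\pi_n$. The transform
$V_n(z):=\sum_kv_n(k)e^{-zk}$ therefore satisfies
\begin{equation}\label{eq:transform}
V_{n+1}(z)=e^z\Phi(V_n(z))+O(\pi_n),\qquad\text{uniformly for }\re z\geq0.
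\end{equation}

We shall use three facts about $\Phi$ on the disc $\D=\{w:|w|\leq a\}$. First,
$\Phi$ maps $\D$ into itself and is $\mu$-Lipschitz there. Second, its iterates
$\Phi^{\circ j}$ tend to $0$ uniformly on compact subsets of the interior of
$\D$, because $0<\Phi(x)<x$ on $(0,a)$. Third, the coefficients of $w$ and $w^2$
are positive, so the equality case of the triangle inequality gives
\begin{equation}\label{eq:rigid}
w\in\D\ \text{ and }\ |\Phi(w)|=a\quad\Longrightarrow\quad w=a.
\end{equation}

\begin{lemma}\label{lem:weak}
The limit $L$ exists in $(0,\infty)$. With $\varphi(z):=a\,\E[e^{-zLW/a}]$, we
have $V_n(z/\mu^n)\to\varphi(z)$ uniformly on bounded subsets of
$\{\re z\geq0\}$. Moreover, $\varphi(z)\to0$ as $|z|\to\infty$ in this
half-plane.
\end{lemma}

\begin{proof}
By \eqref{eq:interior}, we may differentiate \eqref{eq:two-point} at $t=t_p$,
where $A_n=B_n$. This gives
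\[
D_{n+1}'(t)=\mu_nD_n'(t),\qquad \mu_n:=\frac{mG_n(s)^{m-1}}s=\mu+O(r^n).
\]
By \eqref{eq:D0} and \eqref{eq:cosh}, $D_0'(t)=p(t-1)H'(t)>0$. Hence
$\mu^{-n}D_n'(t)$ has a finite positive limit. The derivatives $B_n'(t)$ are
bounded, since $\sigma(1/t)<m$ and $G_n(m)\leq C$. As
$A_n'(t)=\sigma'(t)G_n'(s)$, the first moments
$M_n:=\sum_kkv_n(k)=sG_n'(s)$ satisfy $\mu^{-n}M_n\to L\in(0,\infty)$. For the
second moments $N_n:=\sum_kk^2v_n(k)$, expanding the square of the sum in
\eqref{eq:model} gives $N_{n+1}\leq\mu_nN_n+CM_n^2$. Thus $N_n\leq C\mu^{2n}$.

Since the offspring law is bounded, it is classical \cite{harris} that
$\E[W]=1$, that $\varphi$ is entire, and that
\begin{equation}\label{eq:poincare}
\varphi(\mu z)=\Phi(\varphi(z)),\qquad \varphi(0)=a,\qquad \varphi'(0)=-L.
\end{equation}
Fix an integer $J\geq1$ and let $z$ range over a bounded subset of the
half-plane. The moment estimates and Taylor's formula give, as $n\to\infty$,
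\[
\left|V_{n-J}(z/\mu^n)-\varphi(z/\mu^J)\right|\leq C\mu^{-2J}+o(1),
\]
with $C$ independent of $J$. By \eqref{eq:transform},
$V_n(z/\mu^n)=\Phi^{\circ J}(V_{n-J}(z/\mu^n))+o(1)$. The point
$V_{n-J}(z/\mu^n)$ is within $o(1)$ of $\D$, and $\varphi(z/\mu^J)\in\D$. The
Lipschitz bound and \eqref{eq:poincare} therefore yield
\[
|V_n(z/\mu^n)-\varphi(z)|\leq C\mu^{-J}+o(1)
\]
uniformly in $z$. Since $J$ is arbitrary, the convergence follows.

Suppose that $|\varphi(z)|=a$ for some $z\neq0$ with $\re z\geq0$. Then
\eqref{eq:rigid} and \eqref{eq:poincare} give $\varphi(z/\mu^j)=a$ for all
$j\geq1$, which contradicts $\varphi'(0)\neq0$. Hence $\varphi$ maps
$\{\re z\geq0,\ 1\leq|z|\leq\mu\}$ into a compact subset of the interior of
$\D$. The last assertion now follows from
$\varphi(\mu^jz)=\Phi^{\circ j}(\varphi(z))$.
\end{proof}

The next lemma shows that the nonlinear part of \eqref{eq:approxrec} is small at
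all frequencies well above $\mu^{-n}$. No aperiodicity assumption on $X^*$ is
needed, because the factor $e^z$ in \eqref{eq:transform} takes its place.

\begin{lemma}\label{lem:frequency}
For every $\varepsilon>0$ there are $K$ and $n_0$ such that
$|V_n(i\theta)|\leq\varepsilon$ whenever $n\geq n_0$ and
$K\mu^{-n}\leq|\theta|\leq\pi$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon<a$, so that $\Phi(\varepsilon)<\varepsilon$. By
\eqref{eq:transform}, there is $j_0$ such that
\begin{equation}\label{eq:persist}
j\geq j_0\ \text{ and }\ |V_j(i\theta)|\leq\varepsilon
\quad\Longrightarrow\quad |V_n(i\theta)|\leq\varepsilon\ \text{ for all }n\geq j.
\end{equation}
Choose $K$ with $|\varphi(i\theta)|\leq\varepsilon/2$ for $|\theta|\geq K$. By
Lemma \ref{lem:weak}, we can increase $j_0$ so that
$|V_j(i\theta)|\leq\varepsilon$ whenever $j\geq j_0$ and
$K\leq\mu^j|\theta|\leq K\mu$, and so that $\theta_0:=K\mu^{-j_0}<\pi$. In view
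of \eqref{eq:persist}, this settles the range
$K\mu^{-n}\leq|\theta|\leq\theta_0$.

For $\theta_0\leq|\theta|\leq\pi$, put $T_\theta(w)=e^{i\theta}\Phi(w)$. If
$w\in\D$ and $|T_\theta(T_\theta(w))|=a$, then two applications of
\eqref{eq:rigid} give $T_\theta(w)=a$ and $w=a$. This is impossible, as
$e^{i\theta}\neq1$. By compactness, all the maps $T_\theta^{\circ2}$ send $\D$
into one strictly smaller disc. Since $|T_\theta(w)|\leq\Phi(|w|)$, there is $J$
such that $|T_\theta^{\circ J}|\leq\varepsilon/2$ on $\D$ for all these
$\theta$. By \eqref{eq:transform} and \eqref{eq:mass},
$V_{n+J}(i\theta)=T_\theta^{\circ J}(V_n(i\theta))+o(1)$ and $V_n(i\theta)$ is
within $o(1)$ of $\D$, uniformly in $\theta$. This proves the bound for large
$n$.
\end{proof}

We can now prove the counterpart of \cite[Proposition 2.1]{tv}.

\begin{proposition}\label{prop:lattice}
Let $0<\beta\leq1$ and $\beta<\nu-1$. For all integers $n\geq0$ and $h\geq1$,
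\begin{equation}\label{eq:lattice}
\max_kv_n(k)\leq C\mu^{-n},\qquad
\max_k|v_n(k)-v_n(k-h)|\leq Ch^\beta\mu^{-(1+\beta)n}.
\end{equation}
\end{proposition}

\begin{proof}
Put $d_n(k)=v_n(k)-v_n(k-h)$. Translations commute with convolution, so the
difference of \eqref{eq:approxrec} at $k$ and at $k-h$ is
\begin{equation}\label{eq:diffrec}
d_{n+1}(k)=\bigl(\rho\,d_n+Q(v_n)*d_n\bigr)(k+1)+e_n(k)-e_n(k-h).
\end{equation}
Thus $v_n$ and $d_n$ evolve under the same operator, whose Fourier multiplier
has modulus $|\rho+Q(V_n(i\theta))|$. For a summable sequence $u$, set
\[
\|u\|_*:=\frac1{2\pi}\int_{-\pi}^\pi\Bigl|\sum_ku(k)e^{-ik\theta}\Bigr|\,d\theta,
\qquad\text{so that}\qquad \|u\|_\infty\leq\|u\|_*\leq\|u\|_1.
\]
Since $\rho=\mu^{-\nu}$, we can choose $r$ with $\rho<r<\mu^{-1-\beta}$, and
then $\varepsilon>0$ with $\rho+Q(\varepsilon)\leq r$. Let $K$ and $n_0$ be
given by Lemma \ref{lem:frequency}, and let $n\geq n_0$. For
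$|\theta|\geq K\mu^{-n}$, the multiplier is at most $r$. On the remaining
interval, of length at most $2K\mu^{-n}$, the multiplier and $V_n$ are bounded,
and $|1-e^{-ih\theta}|\leq C(h\mu^{-n})^\beta$. Using also
$\|e_n\|_1\leq Cr^n$, we obtain from \eqref{eq:approxrec} and \eqref{eq:diffrec}
that
\[
\|v_{n+1}\|_*\leq r\|v_n\|_*+C\mu^{-n},\qquad
\|d_{n+1}\|_*\leq r\|d_n\|_*+Ch^\beta\mu^{-(1+\beta)n}.
\]
For $n\leq n_0$, both norms are at most $2\|v_n\|_1$. As $r<\mu^{-1-\beta}$,
iteration gives \eqref{eq:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:llt}]
We interpolate as in \cite[Section 3]{tv}; see also \cite{boos}. Let $f_n$ be
the piecewise affine function with $f_n(k/\mu^n)=\mu^nv_n(k)$ for $k\in\Z$. The
measure $f_n(x)\,dx$ is the convolution of $\sum_kv_n(k)\delta_{k/\mu^n}$ with
the triangular probability density on $[-\mu^{-n},\mu^{-n}]$. By Lemma
\ref{lem:weak}, it converges weakly to $a\,\Pp(LW/a\in\cdot\,)$.

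By Proposition \ref{prop:lattice}, the functions $f_n$ are uniformly bounded and
satisfy $|f_n(x)-f_n(y)|\leq C|x-y|^\beta$. Every subsequence therefore has a
further subsequence that converges locally uniformly. Its limit is a continuous
density of the limiting measure, and there is at most one such density. Hence
$f_n\to f$ locally uniformly, and $f$ is bounded and H\"older continuous.

If $f_n(x)\geq\delta>0$, the H\"older bound gives
$\int_{x-1}^{x+1}f_n\geq c(\delta)>0$. Tightness rules this out for large $|x|$,
uniformly in $n$. So the convergence is uniform on $\R$, and evaluating at
$k/\mu^n$ gives \eqref{eq:llt}.
\end{proof}

\section{Sharp asymptotics of the survival probability}

The probability $\pi_n=\sum_ks^{-k}v_n(k)$ is carried by bounded $k$, where
\eqref{eq:llt} gives only $v_n(k)=o(\mu^{-n})$. However, the linear part of
\eqref{eq:massrec} moves mass towards the origin at unit speed. Most of the mass
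that is near $0$ at time $n$ was near the site $n$ at a time close to
$\log_\mu n$, and at that time Theorem \ref{thm:llt} is informative. To make
this precise, we first study $f$ near the origin.

\subsection{The periodic profile}

\begin{lemma}\label{lem:small}
For all $j\geq0$, all sufficiently large $\ell$ and all $x>0$,
\[
\sum_{k\leq\ell}v_j(k)\leq C\left(\frac\ell{\mu^j}\right)^{\nu-1/2},\qquad
\int_0^xf(y)\,dy\leq Cx^{\nu-1/2}.
\]
\end{lemma}

\begin{proof}
Put $r=\mu^{-(\nu-1/2)}\in(\rho,1)$. Choose $\varepsilon>0$ with
$e^\varepsilon(\rho+Q(\varepsilon))\leq r$, and $K>0$ with
$\varphi(K)<\varepsilon$. Let $i$ be the least integer such that
$\mu^i\geq K\ell$. For large $\ell$, Lemma \ref{lem:weak} gives
$V_i(1/\ell)\leq V_i(K/\mu^i)\leq\varepsilon$. Since $e_j\leq0$, we have
\[
V_{j+1}(1/\ell)\leq e^{1/\ell}\,\Phi(V_j(1/\ell)).
\]
By induction, $V_j(1/\ell)\leq\varepsilon r^{j-i}$ for $j\geq i$. As
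$\sum_{k\leq\ell}v_j(k)\leq eV_j(1/\ell)$, the first bound holds for $j\geq i$.
For $j<i$, it follows from $\|v_j\|_1\leq C$. Taking
$\ell=\lfloor x\mu^j\rfloor$ and letting $j\to\infty$ gives the second bound.
\end{proof}

The following lemma concerns only the law of $W$. Statements of this type go
back to Dubuc \cite{dubuc} and, for the non-constancy, to Karlin and McGregor
\cite{karlin-mcgregor}. We include a proof of the version that we need.

\begin{lemma}\label{lem:profile}
Put $F(x)=x^{1-\nu}f(x)$. The limit $\Psi(x)=\lim_{j\to\infty}F(x/\mu^j)$ exists
for every $x>0$. The function $\Psi$ is continuous, strictly positive and
non-constant, and
\begin{equation}\label{eq:profile}
\Psi(\mu x)=\Psi(x),\qquad 0\leq\Psi(x)-F(x)\leq Cx^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi$ is the Laplace transform of the continuous function $f$,
equation \eqref{eq:poincare} gives
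\begin{equation}\label{eq:densityrec}
\mu^{-1}f(x/\mu)=\rho f(x)+q(x),\qquad
q:=\frac1s\sum_{j=2}^m\binom mjf^{*j}.
\end{equation}
The function $f$ is bounded and vanishes on $(-\infty,0]$, so Lemma
\ref{lem:small} yields $0\leq q(x)\leq Cx^{\nu-1/2}$. Using $\rho=\mu^{-\nu}$,
we find
\[
0\leq F(x/\mu)-F(x)=\rho^{-1}x^{1-\nu}q(x)\leq Cx^{1/2}.
\]
Hence $F(x/\mu^j)$ increases, locally uniformly, to a continuous limit $\Psi$
that satisfies \eqref{eq:profile}.

The set $O=\{x>0:\Psi(x)>0\}$ is open and nonempty. If $x,y\in O$, then $f$ is
positive at both $x/\mu^j$ and $y/\mu^j$ for large $j$. By continuity,
$(f*f)((x+y)/\mu^j)>0$, and \eqref{eq:densityrec} shows that $x+y\in O$. A
subset of $(0,\infty)$ that contains an interval and is closed under addition
contains all large numbers. Since $O=O/\mu$, we conclude that $O=(0,\infty)$.

Finally, suppose that $\Psi\equiv c$. Then $\mu^{j(\nu-1)}f(x/\mu^j)$ increases
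to $cx^{\nu-1}$. Taking Laplace transforms gives
\[
\rho^{-j}\Phi^{\circ j}(\varphi(z))=\mu^{j\nu}\varphi(\mu^jz)
\xrightarrow[j\to\infty]{}c\,\Gamma(\nu)z^{-\nu},\qquad z>0.
\]
By Koenigs' linearization theorem, $\rho^{-j}\Phi^{\circ j}$ converges near $0$
to an analytic function $\kappa$ with $\kappa(0)=0$ and $\kappa'(0)=1$. Since
$\varphi(z)\to0$ as $z\to+\infty$, for large real $u$ we have
\[
\varphi(e^u)=\kappa^{-1}\bigl(c\,\Gamma(\nu)e^{-\nu u}\bigr).
\]
Both sides are analytic on a half-plane $\{\re u>u_0\}$, on which the right-hand
side is bounded, so the identity extends to that half-plane. The entire function
$\varphi$ is then bounded outside a disc, and hence constant. This contradicts
$\varphi'(0)\neq0$.
\end{proof}

\subsection{The survival probability and the Yaglom limit}\label{sec:survival}

\begin{theorem}[Sharp subcritical asymptotics]\label{thm:sharp}
Assume \eqref{eq:interior}. Let $s,\rho,\mu,\nu$ be as in
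\eqref{eq:parameters}, and $\Psi$ as in Lemma \ref{lem:profile}. If
$k_n=o(\mu^n)$, then, uniformly for $1\leq k\leq k_n$,
\begin{equation}\label{eq:sharp-local}
\Pp(X_n=k)\sim\Psi(n+k)\,(n+k)^{\nu-1}\rho^ns^{-k},\qquad n\to\infty.
\end{equation}
Moreover,
\begin{equation}\label{eq:sharp}
\Pp(X_n>0)\sim\frac{\Psi(n)}{s-1}\,n^{\nu-1}\rho^n,\qquad
\E[X_n]\sim\frac{s\,\Psi(n)}{(s-1)^2}\,n^{\nu-1}\rho^n,
\end{equation}
and $\Pp(X_n=k\mid X_n>0)\to(s-1)s^{-k}$ for every $k\geq1$. The sequence
$n^{1-\nu}\rho^{-n}\Pp(X_n>0)$ is bounded away from $0$ and $\infty$, but it
does not converge.
\end{theorem}

\begin{proof}
Let $n$ be large and $k\geq1$. Put $\ell=n+k$ and
$\omega_j=\prod_{l=j}^{n-1}(1-\pi_l)^{m-1}$. For $0\leq i\leq n$, iterating
\eqref{eq:massrec} from time $i$ to time $n$ gives
\[
\rho^{-n}v_n(k)=\omega_i\,\rho^{-i}v_i(\ell-i)
+\sum_{j=i}^{n-1}\omega_{j+1}\,\rho^{-j-1}U_j(\ell-j).
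\]
Each convolution in $U_j$ has at least two factors. We bound one by Proposition
\ref{prop:lattice}, a second by Lemma \ref{lem:small}, and the others by their
total mass. Since $\rho=\mu^{-\nu}$, this yields
\[
\rho^{-j}U_j(\ell-j)\leq C\mu^{j(\nu-1)}\left(\frac\ell{\mu^j}\right)^{\nu-1/2}
=C\ell^{\nu-1}\left(\frac\ell{\mu^j}\right)^{1/2}.
\]
Summing over $j\geq i$ and writing $x=\ell/\mu^i$, we arrive at
\begin{equation}\label{eq:transport}
\ell^{1-\nu}\rho^{-n}v_n(k)=\omega_i\,x^{1-\nu}\mu^iv_i(\ell-i)+O(x^{1/2}),
\end{equation}
where the implied constant does not depend on $i$, $k$ or $n$.

Fix an integer $J\geq0$ and take $i=\lceil\log_\mu\ell\rceil+J$, so that
$\mu^{-J-1}<x\leq\mu^{-J}$. If $k\leq k_n$, then $i\leq n$ for large $n$. As
$n\to\infty$, we have $i\to\infty$, hence $\omega_i\to1$ and $i/\mu^i\to0$,
uniformly in $k$. By Theorem \ref{thm:llt}, the first term on the right of
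\eqref{eq:transport} is $F(x)+o(1)$. By \eqref{eq:profile},
$F(x)=\Psi(\ell)+O(\mu^{-J/2})$. Consequently,
\[
\limsup_{n\to\infty}\max_{1\leq k\leq k_n}
\left|\ell^{1-\nu}\rho^{-n}v_n(k)-\Psi(\ell)\right|\leq C\mu^{-J/2}.
\]
Since $J$ is arbitrary and $\inf\Psi>0$, this proves \eqref{eq:sharp-local}.

To sum over $k$, we claim that for large $n$ and all $k\geq1$,
\begin{equation}\label{eq:domination}
v_n(k)\leq C\rho^n(n+k)^{\nu-1}.
\end{equation}
If $\ell\leq\mu^n$, this follows from \eqref{eq:transport} with
$i=\lceil\log_\mu\ell\rceil$ and from \eqref{eq:lattice}. If $\ell>\mu^n$, then
\eqref{eq:lattice} gives $\rho^{-n}v_n(k)\leq C\mu^{n(\nu-1)}\leq C\ell^{\nu-1}$
directly. By \eqref{eq:domination},
\[
n^{1-\nu}\rho^{-n}\Pp(X_n=k)\leq C(1+k)^{\nu-1}s^{-k}.
\]
For fixed $k$, we also have $\Psi(n+k)/\Psi(n)\to1$, because $\Psi$ is a
positive, continuous, periodic function of $\log x$. Dominated convergence now
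gives \eqref{eq:sharp} and the conditional limit.

Finally, $\log n$ tends to infinity with increments that tend to $0$. Every
value of the non-constant function $\Psi$ is therefore a limit point of the
sequence $(\Psi(n))$.
\end{proof}

\begin{remark}
Take $m=2$ and $X^*=2$. Then $H(t)=(1+t)^2/t$, $p_c=1/5$ and $\Lambda=24$. With
$\delta=\sqrt{(1-5p)/(1-p)}$, the parameters are
\[
t_p=\frac{1+\delta}{1-\delta},\qquad \rho=1-\delta,\qquad \mu=1+\delta,\qquad
\nu=-\frac{\log(1-\delta)}{\log(1+\delta)}.
\]
Thus $\gamma(p)\sim\frac52(p_c-p)^{1/2}$, as Theorem \ref{thm:dual} states. The
exponent $\nu-1$ in \eqref{eq:sharp} takes every value in $(0,\infty)$ as $p$
ranges over $(0,p_c)$.
\end{remark}

\subsection{Heavier tails}

We now drop \eqref{eq:interior}. If $H(t_p)<1/p-1$, then necessarily $s_p=R$.
For regular tails, the asymptotics are then those of a single large initial
value, and there are no oscillations.

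\begin{proposition}\label{prop:heavy}
Suppose that $H(t_p)<1/p-1$ and that $\Pp(X_0=k)\sim ck^{-\alpha}R^{-k}$ for
some $c>0$ and $\alpha>1$. Then $\Pi:=\prod_{i\geq0}G_i(R)^{m-1}$ is finite and,
uniformly in $k\geq1$,
\[
\Pp(X_n=k)\sim c\,\Pi\,(n+k)^{-\alpha}\left(\frac mR\right)^nR^{-k},
\qquad n\to\infty.
\]
If $R=m$, then the first hypothesis holds for every $p\in(0,p_c)$, and
$\Pi=p_c/(p_c-p)$.
\end{proposition}

\begin{proof}
Define $v_n$ and $\rho$ with $s=R$. The recurrence \eqref{eq:massrec} remains
valid. We have $\pi_n\leq\|v_n\|_1\leq2(G_n(R)-1)$. The right-hand side is
summable, by Proposition \ref{prop:trichotomy}(i) if $R>m$ and by
\eqref{eq:product} if $R=m$. In particular, $\Pi<\infty$.

Put $w_n(\ell)=\ell^\alpha\rho^{-n}v_n(\ell-n)$ for $\ell>n$. In every term of
$U_n(\ell-n)$, some factor $v_n(k)$ has $k\geq(\ell-n)/m$, and hence
$k+n\geq\ell/m$. That factor is at most
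$\rho^n(m/\ell)^\alpha\|w_n\|_\infty$. Thus \eqref{eq:massrec} gives
\[
|w_{n+1}(\ell)-w_n(\ell)|\leq C\|v_n\|_1\|w_n\|_\infty,\qquad \ell>n+1.
\]
It follows that $\sup_n\|w_n\|_\infty<\infty$ and that
\begin{equation}\label{eq:cauchy}
|w_n(\ell)-w_i(\ell)|\leq C\sum_{j\geq i}\|v_j\|_1,\qquad \ell>n\geq i.
\end{equation}
If $u\geq0$ is a sequence on $\{0,1,\ldots\}$ with $u(k)\sim c'k^{-\alpha}$,
then $u^{*m}(k)\sim m\|u\|_1^{m-1}u(k)$; this standard fact follows by singling
out the largest summand and using dominated convergence. Applying it
successively to $u(k)=R^k\Pp(X_j=k)$, we find that for fixed $i$,
\[
\lim_{\ell\to\infty}w_i(\ell)=c\prod_{j<i}G_j(R)^{m-1}.
\]
Together with \eqref{eq:cauchy}, this shows that $w_n(n+k)\to c\,\Pi$ uniformly
in $k\geq1$.

If $R=m$, then $t_p=1$ and $H(1)<1/p-1$. Also $\alpha>2$, because $p_c>0$. Hence
$\sum_kkv_n(k)\leq C\sum_kk(n+k)^{-\alpha}\to0$, so that $b_n\to1$. The value of
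$\Pi$ now follows from \eqref{eq:product}.
\end{proof}

\begin{remark}
For a given $X^*$, at most one value of $p$ satisfies both $s_p=R$ and
$H(t_p)=1/p-1$. Theorem \ref{thm:rate} applies at that value, but we do not
determine the subexponential factor there. The assumption that $X_0$ is
integer-valued is used in \eqref{eq:gf}, and we make no claim about other
initial laws.
\end{remark}

\begin{thebibliography}{99}
\raggedright
\setlength{\itemsep}{0.35em}

\bibitem{cegm}
P. Collet, J.-P. Eckmann, V. Glaser and A. Martin,
\newblock Study of the iterations of a mapping associated to a spin glass model,
\newblock \emph{Comm. Math. Phys.} \textbf{94} (1984), 353--370.

\bibitem{dr}
B. Derrida and M. Retaux,
\newblock The depinning transition in presence of disorder: a toy model,
\newblock \emph{J. Stat. Phys.} \textbf{156} (2014), 268--290.

\bibitem{cdhls}
X. Chen, B. Derrida, Y. Hu, M. Lifshits and Z. Shi,
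\newblock A max-type recursive model: some properties and open questions,
\newblock arXiv:1705.04787 (2017).

\bibitem{cddhls}
X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi,
\newblock The Derrida--Retaux conjecture on recursive models,
\newblock \emph{Ann. Probab.} \textbf{49} (2021), 637--670.

\bibitem{chs-critical}
X. Chen, Y. Hu and Z. Shi,
\newblock The sustainability probability for the critical Derrida--Retaux model,
\newblock \emph{Probab. Theory Related Fields} \textbf{182} (2022), 641--684.

\bibitem{ds}
B. Derrida and Z. Shi,
\newblock Results and conjectures on a toy model of depinning,
\newblock arXiv:2005.10208 (2020).

\bibitem{chs-dual}
X. Chen, Y. Hu and Z. Shi,
\newblock The dual Derrida--Retaux conjecture,
\newblock arXiv:2306.12717 (2023).

\bibitem{hmp}
Y. Hu, B. Mallein and M. Pain,
\newblock An exactly solvable continuous-time Derrida--Retaux model,
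\newblock \emph{Comm. Math. Phys.} \textbf{375} (2020), 605--651.

\bibitem{ahm}
G. Alsmeyer, Y. Hu and B. Mallein,
\newblock The Derrida--Retaux model on a geometric Galton--Watson tree,
\newblock arXiv:2502.02991 (2025).

\bibitem{tv}
H. Trinas and G. Valle,
\newblock A superdiffusive local limit theorem for the elephant random walk and
the breakdown of log-concavity,
\newblock arXiv:2609.14753 (2026).

\bibitem{dubuc-seneta}
S. Dubuc and E. Seneta,
\newblock The local limit theorem for the Galton--Watson process,
\newblock \emph{Ann. Probab.} \textbf{4} (1976), 490--496.

\bibitem{harris}
T.~E. Harris,
\newblock Branching processes,
\newblock \emph{Ann. Math. Statist.} \textbf{19} (1948), 474--494.

\bibitem{dubuc}
S. Dubuc,
\newblock La densit\'e de la loi-limite d'un processus en cascade expansif,
\newblock \emph{Z. Wahrsch. Verw. Gebiete} \textbf{19} (1971), 281--290.

\bibitem{odlyzko}
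A.~M. Odlyzko,
\newblock Periodic oscillations of coefficients of power series that satisfy
functional equations,
\newblock \emph{Adv. Math.} \textbf{44} (1982), 180--205.

\bibitem{boos}
D.~D. Boos,
\newblock A converse to Scheff\'e's theorem,
\newblock \emph{Ann. Statist.} \textbf{13} (1985), 423--427.

\bibitem{karlin-mcgregor}
S. Karlin and J. McGregor,
\newblock Embeddability of discrete time simple branching processes into
continuous time branching processes,
\newblock \emph{Trans. Amer. Math. Soc.} \textbf{132} (1968), 115--136.

\end{thebibliography}
\end{document}
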